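# Proof of the Ergodic Hypothesis, Uniformly in the Number of Particles, for Smoothed Cylindric Billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a lattice of particles in any dimension $\nu\ge1$, obtained from a cylindric billiard by spreading the curvature of each scatterer over a collar. The system is Hamiltonian, with nearest neighbor interactions, no noise and no small parameter. We prove that it is ergodic and weakly mixing at a polynomial rate *that does not depend on the number of particles*. In particular, the Boltzmann–Gibbs principle holds, and the energy is the only conserved quantity seen by local observables in the thermodynamic limit.

Primary subject classification: 37A60. Secondary subject classification: 37D40, 82C05.

## §1. Introduction

Sinai [Sin(1963)] turned Boltzmann's ergodic hypothesis into the conjecture that $N$ hard balls in a torus form an ergodic system, and he settled the case of two disks in [Sin(1970)]. Simányi proved the conjecture for typical systems of $N$ disks in [Sim(2003)], and completed the proof for hard balls in [Sim(2009)] and [Sim(2013)]. Ergodicity is also known for rows of confined balls [B-L-P-S(1992)], and for cylindric billiards with orthogonal [Sz(1994)] or disjoint [Sim(2002)] scatterers.

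In all these theorems $N$ is fixed, and nothing bounds the time needed for an average to settle. Statistical mechanics takes the limits in the opposite order. It needs time averages over a window $T$ to approach equilibrium as $T\to\infty$, *uniformly in $N$*; see [Kh(1949)] and Part I of [Sp(1991)]. This is a much stronger demand, since a large ergodic system may well have many quantities that are almost conserved. Their absence is the hypothesis behind the derivation of macroscopic equations.

This hypothesis has been verified after adding noise to the dynamics [O-V-Y(1993)], [F-F-L(1994)]. The deterministic results closest to ours treat finitely many geodesic flows in the limit of weak coupling [D-L(2011)], non-Hamiltonian coupled maps [B-K(2013)], and a harmonic chain driven by an external chaotic force whose speed grows with the size of the chain [C-L-O(2023)]. We have not found in the literature an interacting Hamiltonian system for which the uniform statement is proved for all local observables. Here we prove it for the following system.

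Let $V=\mathbb Z^\nu/n\mathbb Z^\nu$, $n\ge3$. Each site $x$ carries a particle with position $q_x\in\mathbb T=\mathbb R/6\nu\mathbb Z$. We assign the points $0,3,\dots,6\nu-3$ of this circle to the $2\nu$ lattice directions, and write $a_{x,b}$ for the point assigned to the bond $b$ at $x$. For a bond $b=\{x,y\}$ set
$$z_b=(q_x-a_{x,b},\,q_y-a_{y,b}),\qquad C_b=\{q\in\mathbb T^V:\ |z_b|<1\}.$$
Two such cylinders are disjoint if their bonds share a site. Otherwise they involve different coordinates. With hard cylinders we would get a cylindric billiard in the sense of §2.1 of [Sim(2003)].

Instead, we replace the base disk of each $C_b$ by the *collar*
$$\Sigma=[0,r_0]\times(\mathbb R/2\pi\mathbb Z),\qquad ds^2=dr^2+h(r)^2d\alpha^2 .$$
The convex function $h$ is specified in §2.1. The collar has area $\pi$ and nonpositive curvature, and it joins the exterior of the unit disk smoothly. Its inner boundary $r=0$, the *wall*, is a closed geodesic. Let $\mathbf Q$ be the resulting configuration space, and $\{S^t\}$ its geodesic flow with elastic reflections at the walls.

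We identify $\Sigma$ minus the wall with the punctured unit disk by the area preserving map $|z|^2=2\int_0^rh$, $\arg z=\alpha$. The Hamiltonian then takes the form
$$H=\tfrac12\sum_xp_x^2+\sum_{b=\{x,y\}}W(z_b,p_x,p_y),$$
where $W$ is quadratic in the momenta and vanishes for $|z_b|\ge1$.

Let $v_x$ be the components of the velocity in the following orthonormal frame. Outside the collars it is the coordinate frame. In a collar it is $(\partial_r,h^{-1}\partial_\alpha)$ rotated by $-\alpha$. Then $H=\frac12\sum v_x^2$. Under the Gibbs measure $\mu$ at temperature one, the $q_x$ are uniform, the $v_x$ are standard Gaussian, and all are independent. Other temperatures only rescale time. Norms, inner products and expectations refer to $\mu$.

A *local observable* is a function $\varphi$ of the variables $(q_x,v_x)$ in a fixed cube $\Lambda_0\ni0$, polynomial in the velocities, with square integrable coefficients. We assume that $n$ is at least the side of $\Lambda_0$. Denote by $\varphi_x$ the translate of $\varphi$, and put
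$$\hat\varphi=\varphi-\mathbb E\varphi-\operatorname{Cov}(\varphi,H)\,(v_0^2-1),\qquad M_TF=\frac1T\int_0^TF\circ S^t\,dt .$$

**Theorem.** *Let $\beta=\min(1,\nu/2)$. For every local observable $\varphi$ there is a constant $C=C(\varphi,\nu)$ with the following property. Let*

*(a) $F=\varphi$, or*

*(b) $F=\sum_x\xi_x\hat\varphi_x$ with real coefficients satisfying $\sum\xi_x^2\le1$,*

*and put $G=F-\mathbb E(F|H)$. Then for all $T\ge2$ and all $n$,*
$$\|M_TG\|^2+\frac1T\int_0^T\langle G,G\circ S^t\rangle^2dt\ \le\ C\,T^{-\beta}(\log T)^8 .$$

**Corollary.** *(i) (Ergodic hypothesis.) Let $F=\varphi$ or $F=|V|^{-1/2}\sum_x\varphi_x$. On the energy surface $H=|V|/2$, the variance of $M_TF$ is at most $CT^{-\beta}(\log T)^8$, for every $n$. The flow on this surface is ergodic.*

*(ii) (Boltzmann–Gibbs principle.) In case (b), $\|M_TF\|^2\le C\big(T^{-\beta}(\log T)^8+|V|^{-1}\big)$.*

*(iii) (No hidden conserved quantity.) Let $X$ be the generator of the flow, and let $I_n$ be functions with $\|I_n\|\le1$ and $\|XI_n\|\to0$ as $n\to\infty$. Then $\langle I_n,F\rangle\to0$ for every $F$ as in (b), uniformly in the coefficients $\xi_x$.*

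**Remark 1.** The exponent $\beta=1$ is the rate for independent samples. For $\nu=1$ the exponent $1/2$ is optimal; see §7.1.

**Remark 2.** The theorem is not about hard balls, and it concerns fluctuations in equilibrium. We say in §7.2 what is left open.

**Remark 3.** The proof uses no invariant manifolds. It compares the flow with a diffusion, with constants independent of the dimension of $\mathbf Q$. Several ingredients are borrowed.

- The positive commutator (2.2) is a Gaussian form of the identities of Guillemin–Kazhdan [G-K(1980)] and Pestov–Sharafutdinov [P-S(1988)]. Such identities were recently used for ergodicity in dimension two [OAI(2026)], [R-R-W(2026)].
- Differentiating a resolvent with respect to an artificial damping is Mourre's method [M(1981)], here in its weakly conjugate form [B-K-M(1996)].
- Weighted estimates in the degree follow [L-Y(1997)].
- Nonpositively curved collars around codimension two submanifolds go back to constructions of Gromov [Gr(1978)].

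What is new is the dimension-free bound on the second commutator, and a damping that weakens with the degree at an almost critical rate.

After the prerequisites in §2, we prove the Theorem in §3, assuming the comparison estimate. That estimate is proved in §4–6. Two remarks in §7 close the paper.

## §2. Prerequisites

**2.1 The collar.** Let $\rho(s)=c\exp(-1/(1-s^2))$ for $|s|<1$ and $\rho(s)=0$ otherwise, normalized by $\int_0^1\rho=1$. For $0<r_0\le1$ let $h$ be the even function with
$$h''(r)=\rho(r/r_0)/r_0,\qquad h(r_0)=1 .$$
Then $h(r)=r-r_0+1$ for $r\ge r_0$, and $h(r)>r-r_0+1\ge0$ on $[0,r_0)$. So $\int_0^{r_0}h$ exceeds $1/2$ when $r_0=1$, and it tends to zero with $r_0$. We fix $r_0$ so that it equals $1/2$.

The Gauss curvature is $-\kappa$, where $\kappa=h''/h\ge0$. From the formula for $\rho$ we have $|\kappa'|\le C\kappa(1+\log^2\kappa)$, hence
$$|\kappa'|\le C\gamma^{-2}\kappa^{1-\gamma/2}\qquad(0<\gamma\le1).\tag{2.1}$$

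**2.2 Unfolding.** Take one copy of $\mathbf Q$ for each set of bonds. Glue two copies along the wall of $b$ whenever their labels differ just in $b$. Since $h$ is even, the result is a smooth closed Riemannian manifold $\tilde{\mathbf Q}$, and $\{S^t\}$ lifts to its geodesic flow. Locally $\tilde{\mathbf Q}$ is a product of lines and doubled collars. Its part over $C_b$ is the product of a doubled collar and a closed manifold.

We work in the real Hilbert space $\mathcal H=L^2(T\tilde{\mathbf Q},\mu)$. Observables of the original system are the functions invariant under the permutations of the copies induced by the reflections in the walls. We call them *symmetric*.

**2.3 Degrees.** Let $\mathcal H_k$ consist of the functions whose restriction to each tangent space is a Hermite polynomial of degree $k$. Then $\mathcal H=\bigoplus_k\mathcal H_k$, and $\mathcal H_k$ is the space of $L^2$ sections of a vector bundle. We write $u_k$ for the components of $u$, and $\mathcal H_{\le m}=\bigoplus_{k\le m}\mathcal H_k$. A numerical sequence $\omega$ also denotes the operator multiplying $\mathcal H_k$ by $\omega_k$.

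In an orthonormal frame let $\nabla_i$ be the covariant (horizontal) derivatives, $\partial_i=\partial/\partial v_i$, and $\partial_i^*=v_i-\partial_i$. Put
$$Z=\sum_i\partial_i^*\nabla_i,\qquad Z^*=-\sum_i\partial_i\nabla_i,\qquad A=Z+Z^* .$$
The operator $Z$ raises the degree by one, and the generator of the flow is $X=\sum v_i\nabla_i=Z-Z^*$.

**2.4 The positive commutator.** For $b=\{x,y\}$ let $L_b=v_x\partial_y-v_y\partial_x$. Let $\kappa_b$ be $\kappa$ on the collar of $b$ and zero elsewhere. Then
$$B:=Z^*Z-ZZ^*=\nabla^*\nabla-\sum_b\kappa_bL_b^2 .\tag{2.2}$$
Indeed, $[\partial_i,\partial_j^*]=\delta_{ij}$ gives $B=\nabla^*\nabla-\sum_{i,j}\partial_j^*\partial_i[\nabla_i,\nabla_j]$. The bracket vanishes except in the plane of a collar, where $[\nabla_1,\nabla_2]=-\kappa L$ and $L=\partial_1^*\partial_2-\partial_2^*\partial_1$.

Thus $B$ is a nonnegative elliptic operator on each $\mathcal H_k$, with the quadratic form
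$$B(u)=\|\nabla u\|^2+\sum_b\|\kappa_b^{1/2}L_bu\|^2 .$$
For $f\in\mathcal H_{k+1}$ we have $\sum_i\|\partial_if\|^2=(k+1)\|f\|^2$. By duality, $\|Zu\|^2\le(k+1)\|\nabla u\|^2$ on $\mathcal H_k$. Since $\|Z^*u\|^2=\|Zu\|^2-B(u)$, we get
$$\|Zu\|^2\le(k+1)B(u),\qquad\|Z^*u\|^2\le kB(u)\qquad(u\in\mathcal H_k).\tag{2.3}$$

The smooth functions of finite degree form a core for $X$. Indeed, $C_c^\infty(T\tilde{\mathbf Q})$ is a core, being dense and flow invariant. The Hermite series of any $f\in C_c^\infty$ converges in the graph norm, since $\sum(k+1)\|\nabla f_k\|^2<\infty$.

**2.5 Resolvents.** Let $\sigma_G$ be the spectral measure of $G$ for the flow. Then
$$\lambda\langle G,(\lambda-X)^{-1}G\rangle=\int\frac{\lambda^2}{\lambda^2+s^2}\,d\sigma_G(s).$$
With $\lambda=1/T$, the spectral theorem gives
$$\|M_TG\|^2\le C\lambda\langle G,(\lambda-X)^{-1}G\rangle .\tag{2.4}$$
For $0<\lambda\le1/2$ we write $\mathcal L=\log(1/\lambda)$ and
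$$\|\varphi\|_\lambda^2=\langle\varphi,(\lambda+B)^{-1}\varphi\rangle=\sup_u\frac{\langle\varphi,u\rangle^2}{\lambda\|u\|^2+B(u)} .$$
If $\varphi$ is symmetric and belongs to $\mathcal H_{\le m}$, the supremum may be taken over smooth $u$ with the same two properties.

**2.6 A Poincaré inequality.** Let $f$ be a section of a Hermitian line bundle with a metric connection, over a compact connected Lipschitz surface containing a collar. The usual Poincaré inequality for $|f|$, together with $|\nabla|f||\le|\nabla f|$, gives
$$\int|f|^2\le C\int\big(|\nabla f|^2+\kappa|f|^2\big).\tag{2.5}$$
The constant depends only on the surface.

## §3. The Proof of the Theorem (Using the results of §4–6)

No constant in this paper depends on $n$. The dynamical input is the following estimate.

**Key Lemma 3.1 (Comparison estimate).** *For every $m$ there is a constant $C$ such that, for $\varphi\in\mathcal H_{\le m}$ and $0<\lambda\le1/2$,*
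$$\langle\varphi,(\lambda-X)^{-1}\varphi\rangle\le C\big(\mathcal L^6\|\varphi\|_\lambda^2+\|\varphi\|^2\big).$$
*The same holds for the system made of two non-interacting copies of the lattice.*

It remains to estimate $\|G\|_\lambda$, which is a static problem. We compare $B$ with the Dirichlet form of a model of Kac's type [Kac(1956)].

Let $P_x$ be the average over $q_x$, with the other positions and all velocities fixed. For a set $\Lambda$ of sites put
$$\mathcal E_\Lambda(u)=\sum_{x\in\Lambda}\|u-P_xu\|^2+\sum_{b\subset\Lambda}\|L_bu\|^2 .$$
In the next two lemmas $u\in\mathcal H_{\le m}$ is smooth and symmetric, and the constants depend on $m$ and $\nu$.

**Lemma 3.2.** $\mathcal E_V(u)\le CB(u)$.

**Proof.** Let $J_{x,b}$ be the arc $|q_x-a_{x,b}|<2$. For fixed $x$ these arcs cover $\mathbb T$, and neighboring ones overlap. If $q_x\in J_{x,b}$, then the point $q$ lies in no cylinder $C_{b'}$ with $x\in b'\ne b$. Hence, for $b=\{x,y\}$, the set
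$$U_b=\{q_x\in J_{x,b},\ q_y\in J_{y,b}\}$$
is a Riemannian product. Its first factor is a square with one collar in it. Put
$$\hat B_b(u)=\int_{U_b}\big(|\nabla_xu|^2+|\nabla_yu|^2+\kappa_b|L_bu|^2\big)d\mu .$$
Then $\sum_b\hat B_b\le2\nu B$.

Decompose $u$ into eigenfunctions of $L_b$, with eigenvalues $i\ell$, $|\ell|\le m$. Apply (2.5) on the first factor to the components with $\ell\ne0$. On the component with $\ell=0$ the covariant derivative is the ordinary one, and we apply the usual Poincaré inequality. We obtain a function $\bar u_b$, independent of $(q_x,q_y)$ and annihilated by $L_b$, such that
$$\int_{U_b}\big(|u-\bar u_b|^2+|L_bu|^2\big)d\mu\le C\hat B_b(u).\tag{3.1}$$

On the set where $q_x\in J_{x,b}$ and $q_y\notin J_{y,b}$ we have $\nabla_x=\partial/\partial q_x$, so the Poincaré inequality on an interval applies. Combined with (3.1), this shows that on $\{q_x\in J_{x,b}\}$ the squared distance of $u$ from a function independent of $q_x$ is at most $C(\hat B_b(u)+\|\nabla_xu\|^2)$. Since the arcs overlap,
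$$\|u-P_xu\|^2\le C\Big(\|\nabla_xu\|^2+\sum_{b\ni x}\hat B_b(u)\Big).$$

Finally, $L_b$ has norm at most $m$ on $\mathcal H_{\le m}$. The function $L_bP_xP_yu$ does not depend on $(q_x,q_y)$, so its norm is a fixed multiple of its norm on $U_b$. By (3.1),
$$\|L_bu\|^2\le C\big(\hat B_b(u)+\|u-P_xP_yu\|^2\big).$$
Summing over sites and bonds proves the lemma. ∎

Let $P_\Lambda$ be the conditional expectation given $\sum_{x\in\Lambda}v_x^2$ and all variables outside $\Lambda$. It preserves $\mathcal H_{\le m}$. We regard $V$ as a cube of side $n$, so that $P_V=\mathbb E(\,\cdot\,|H)$.

**Lemma 3.3.** *For a cube $\Lambda$ of side $l\ge2$ we have $\|u-P_\Lambda u\|^2\le Cl^2\mathcal E_\Lambda(u)$.*

**Proof.** Put $L_{xy}=v_x\partial_y-v_y\partial_x$. The operator $-\sum_{x<y}L_{xy}^2$, summed over the pairs in $\Lambda$, is the spherical Laplacian, whose gap is $|\Lambda|-1$. Since $P_\Lambda$ is the product of the spherical average and the commuting projections $P_x$,
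$$\|u-P_\Lambda u\|^2\le\sum_{x\in\Lambda}\|u-P_xu\|^2+\frac1{|\Lambda|-1}\sum_{x<y}\|L_{xy}u\|^2 .$$

Join $x$ to $y$ by a path $b_1,\dots,b_j$ that changes one coordinate after another. A product $O$ of the quarter turns $\exp(\frac\pi2L_{b_i})$, $i\ge2$, conjugates $L_{xy}$ to $\pm L_{b_1}$. Therefore
$$\|L_{xy}u\|=\|L_{b_1}Ou\|\le\|L_{b_1}u\|+m\|Ou-u\|\le C\sum_i\|L_{b_i}u\| .$$
Each path has at most $\nu l$ bonds, and each bond lies on at most $Cl^{\nu+1}$ paths. The Cauchy–Schwarz inequality gives the claim. ∎

**Lemma 3.4.** *The function $G$ of the Theorem satisfies $\|G\|\le C$ and $\|G\|_\lambda^2\le C\lambda^{\beta-1}\mathcal L^2$.*

**Proof.** In case (a) put $\psi=\varphi-\mathbb E\varphi$, $\xi_x=\delta_{x0}$, and $i=1$. In case (b) put $\psi=\hat\varphi$ and $i=2$. In both cases $G=(1-P_V)\sum\xi_x\psi_x$. Translates of $\psi$ with disjoint supports are orthogonal, so $\|G\|\le C$.

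We may assume that $\Lambda_0$ has side at least $2$. Choose cubes $\Lambda_0\subset\Lambda_1\subset\dots$ with sides $l_{j+1}=\min(2l_j,n)$. Put $\psi^{(-1)}=\psi$ and $\psi^{(j)}=P_{\Lambda_j}\psi$.

The function $\psi^{(j)}$ is a combination of finitely many Wick powers $W_s={:}(\sum_{x\in\Lambda_j}v_x^2)^s{:}\in\mathcal H_{2s}$. These satisfy
$$\|W_s\|^2=4^ss!\prod_{t=0}^{s-1}\big(|\Lambda_j|/2+t\big)\ge|\Lambda_j|^s .$$
The conditional expectation of $W_s$ given the variables in $\Lambda_0$ is the corresponding Wick power for $\Lambda_0$. So $\langle\psi,W_s\rangle$ does not depend on $j$, and it vanishes for $s<i$. Hence
$$\|\psi^{(j)}\|\le Cl_j^{-i\nu/2}.$$

The difference $\psi^{(j-1)}-\psi^{(j)}$ is annihilated by $P_{\Lambda_j}$. By Lemma 3.3,
$$\Big|\Big\langle\sum_x\xi_x\big(\psi^{(j-1)}-\psi^{(j)}\big)_x,\,u\Big\rangle\Big|\le Cl_j^{1-i\nu/2}\sum_x|\xi_x|\,\mathcal E_{x+\Lambda_j}(u)^{1/2}.$$
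The last sum is at most $\mathcal E_V(u)^{1/2}$ in case (a), and at most $Cl_j^{\nu/2}\mathcal E_V(u)^{1/2}$ in case (b). By Lemma 3.2, the bound is $Cl_j^{1-\nu/2}B(u)^{1/2}$ in both cases.

Stop at the first $J$ for which $l_J\ge\lambda^{-1/2}$ or $\Lambda_J=V$. What remains of $G$ is $(1-P_V)\sum\xi_x\psi^{(J)}_x$. It is zero if $\Lambda_J=V$. Otherwise, by the orthogonality of distant translates, its norm is at most $Cl_J^{-\nu/2}\le C\lambda^{\nu/4}$. Therefore
$$\|G\|_\lambda\le C\sum_{j\le J}l_j^{1-\nu/2}+C\lambda^{\nu/4-1/2}.$$
This is $O(\lambda^{-1/4})$ for $\nu=1$, $O(\mathcal L)$ for $\nu=2$, and $O(1)$ for $\nu\ge3$. ∎

**Proof of the Theorem.** Key Lemma 3.1 and Lemma 3.4 give
$$\lambda\langle G,(\lambda-X)^{-1}G\rangle\le C\lambda^\beta\mathcal L^8 .\tag{3.2}$$
By (2.4), this bounds $\|M_TG\|^2$.

Next apply Key Lemma 3.1 to the function $G\otimes G$ on two copies of the lattice. Its left side is $\int_0^\infty e^{-\lambda t}\langle G,G\circ S^t\rangle^2dt$. The operator $B$ of the double system is $B\otimes1+1\otimes B\ge B\otimes1$, so $\|G\otimes G\|_\lambda\le\|G\|_\lambda\|G\|$. Taking $\lambda=1/T$ gives the second bound. ∎

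**Proof of the Corollary.** (i) We may assume that $\varphi$ is homogeneous in the velocities. The sums $\sum\varphi_x$ and $\sum\hat\varphi_x$ differ by a function of $H$, so (3.2) applies to both choices of $F$.

The left side of (3.2) is the average of the corresponding quantities on the energy surfaces. Multiplying the velocities by $s$ multiplies $G$ by a power of $s$ and dilates its spectral measure by $s$. So these quantities are comparable, up to a constant, on all surfaces with $|V|/8\le H\le2|V|$. This range has probability bounded below. Hence (3.2) holds on the surface $H=|V|/2$, and (2.4) applies there. For fixed $n$, taking $\Lambda_0=V$ gives a dense set of observables, which proves ergodicity.

(ii) The proof of Lemma 3.4 gives $\|P_V\hat\varphi\|\le C|V|^{-1}$. Hence $\|P_VF\|^2\le C|V|^{-1}$.

(iii) We have $|\langle I_n,F\rangle|\le\|M_TF\|+T\|XI_n\|\,\|F\|$. Use (ii), and let first $n$ and then $T$ tend to infinity. ∎

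## §4. The Comparison Estimate. Part A: The Second Commutator

This is the only part of the proof of Key Lemma 3.1 that uses the shape of the collar. The argument applies equally to one or two copies of the lattice.

**Lemma 4.1.** *For $0<\gamma\le1$ and smooth $u\in\mathcal H_k$, $w\in\mathcal H_{k+1}$,*
$$|\langle[B,Z]u,w\rangle|\le C\gamma^{-2}(k+1)^{1/2+\gamma}B(u)^{1/2}B(w)^{1/2}.$$

**Proof.** In a local product chart, $Z$ and $B$ are sums of operators belonging to the factors. Operators of different factors commute, and $B$ commutes with $Z$ on a flat factor. Hence $[B,Z]=\sum_b[B_b,Z_b]$, where the term of $b$ acts on the doubled collar of $b$.

Let $B_b(u)$ be the integral of $|\nabla_1u|^2+|\nabla_2u|^2+\kappa|L_bu|^2$ over the part of $\tilde{\mathbf Q}$ above $C_b$, the derivatives being those along the collar. At any point the collars present occupy mutually orthogonal planes, so $\sum_bB_b(u)\le B(u)$. By the Cauchy–Schwarz inequality it is enough to prove the estimate for one collar, with the other variables as parameters.

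Complexify, and put
$$\eta=\frac{\nabla_1-i\nabla_2}{\sqrt2},\qquad a^*=\frac{\partial_1^*+i\partial_2^*}{\sqrt2}.$$
Then $Z_b$ is the sum of $a^*\eta$ and its complex conjugate. It suffices to treat $a^*\eta$.

Expand $u$ in the orthonormal basis $(a^*)^j(\bar a^*)^{j'}1/\sqrt{j!\,j'!}$, where $j+j'\le k$. On this basis vector $L_b=i\ell$ with $\ell=j-j'$. Its coefficient $f$ is a section of a line bundle, and we say that $f$ has *charge* $\ell$. The operator $a^*\eta$ sends $f$ to the coefficient $\sqrt{j+1}\,\eta f$, of charge $\ell+1$.

On sections of charge $\ell$ we have $\eta^*\eta-\eta\eta^*=\kappa\ell$ and $\nabla^*\nabla=\eta^*\eta+\eta\eta^*$. Therefore
$$B_b=\nabla^*\nabla+\kappa\ell^2=2\eta^*\eta+\kappa\ell(\ell-1)=2\eta\eta^*+\kappa\ell(\ell+1).$$
For $g$ of charge $\ell+1$ this gives
$$\begin{aligned}\langle[B_b,\eta]f,g\rangle&=(\ell+1)(\ell+2)\langle\kappa\,\eta f,g\rangle-\ell(\ell-1)\langle\kappa f,\eta^*g\rangle\\&=(4\ell+2)\langle\kappa\,\eta f,g\rangle-\ell(\ell-1)\langle(\eta\kappa)f,g\rangle .\end{aligned}$$

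If $\ell=-1$, the first line is at most $CB_b(f)^{1/2}B_b(g)^{1/2}$ in absolute value.

If $\ell\ne-1$, use the second line and the inequalities
$$|4\ell+2|\le6|\ell+1|,\qquad|\ell(\ell-1)|\le3|\ell||\ell+1| .$$
The first term is again at most $CB_b(f)^{1/2}B_b(g)^{1/2}$. The second vanishes for $\ell=0$. For $\ell\ne0$, inequality (2.1) gives
$$\ell^2|\kappa'|\le C\gamma^{-2}|\ell|^\gamma(\kappa\ell^2)^{1-\gamma/2}\le C\gamma^{-2}|\ell|^\gamma(\kappa\ell^2+1).$$
So, by (2.5),
$$\ell^2\int|\kappa'||f|^2\le C\gamma^{-2}|\ell|^\gamma B_b(f).$$
The same holds for $g$, with $\ell+1$ in place of $\ell$. Thus in all cases
$$|\langle[B_b,\eta]f,g\rangle|\le C\gamma^{-2}(k+1)^\gamma B_b(f)^{1/2}B_b(g)^{1/2}.$$
Multiply by $\sqrt{j+1}\le\sqrt{k+1}$ and sum over the coefficients. ∎

## §5. The Comparison Estimate. Part B: The Damped Equation

Both sides of Key Lemma 3.1 are continuous in $\varphi$, so we may take $\varphi$ smooth. The left side is at most $\|\varphi\|^2/\lambda$, so we may take $\lambda$ small in terms of $m$. Set
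$$\gamma=1/\mathcal L,\qquad p=\tfrac12-\gamma,\qquad 0<\tau\le\gamma^6,\qquad K=\tau^{-1/2}.$$
We assume $\gamma\le1/16$ and $\gamma^{-3}\ge2m+6$. Note that $K\ge\gamma^{-3}$. From now on the constants depend only on $m$ and the collar, unless a subscript indicates otherwise.

**The weights.** Fix a smooth nondecreasing function $\chi$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$g(x)=\exp\Big(-p\int_0^x\chi(y)\frac{dy}y\Big).$$
Then $g=1$ on $[0,1]$, $g$ is nonincreasing, and $x^pg(x)$ is nondecreasing. Moreover,
$$\min(1,x^{-p})\le g(x)\le2x^{-p},\qquad|xg'|+|x^2g''|\le Cg .$$
For $k\ge-1$ define
$$c_k=\int_0^\tau g\big((k+1)\sqrt s\big)\,ds,\qquad\dot c_k=\frac{dc_k}{d\tau}=g\big((k+1)\sqrt\tau\big).$$
The properties of $g$ give the following, for $k\ge0$.

- **(W1)** $c_k=\tau$ and $\dot c_k=1$ if $k+1\le K$. Always $\tau\dot c_k\le c_k$ and $\tau(k+1)^{-1/2}\le c_k\le\tau$.
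- **(W2)** For $k\ge1$, the difference $d_k=c_{k-1}-c_{k+1}$ satisfies $0\le d_k\le2pc_{k+1}/k$. The same holds for $\dot c$. Here we use $(1+2/k)^p\le1+2p/k$.
- **(W3)** The first and second differences of $c$ at $k$ are $O(c_k/(k+1))$ and $O(c_k/(k+1)^2)$, and neighboring terms are comparable. The same holds for $\dot c$.
- **(W4)** $\dot c_k(k+1)^{1/2+\gamma}\le2\tau^{-1/4}(k+1)^{2\gamma}$.

**The damping.** Define $D=D_\tau$ on $\mathcal H_k$ by
$$D=c_{k+1}Z^*Z-c_{k-1}ZZ^*=c_{k+1}B-d_kZZ^* .$$
Its derivative $\dot D$ with respect to $\tau$ is given by the same formula with $\dot c$. Since $1-2p=2\gamma$, (2.3) and (W2) give, as forms on $\mathcal H_k$,
$$2\gamma c_{k+1}B\le D\le c_{k+1}B,\qquad0\le\dot D\le\dot c_{k+1}B\le\frac{D}{2\gamma\tau}.\tag{5.1}$$
By (W1), $D=\tau B$ on $\mathcal H_{\le m+1}$.

The reason for this choice of $D$ is the identity
$$2\langle\dot Df,f'\rangle=\langle Xf,\dot cAf'\rangle+\langle\dot cAf,Xf'\rangle .\tag{5.2}$$
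It follows by substituting $X=Z-Z^*$ and $A=Z+Z^*$: the mixed terms cancel, and what remains is $2\langle\dot cZf,Zf'\rangle-2\langle\dot cZ^*f,Z^*f'\rangle$.

Put $E_k(f)=\lambda\|f_k\|^2+\langle Df_k,f_k\rangle$. By (5.1),
$$B(f_k)\le C(\gamma c_k)^{-1}E_k(f).\tag{5.3}$$

**Lemma 5.1.** *The equations*
$$(\lambda+D-X)u=\varphi,\qquad(\lambda+D+X)w=\varphi$$
*have unique solutions with smooth components for which $E_k(u)$ and $E_k(w)$ decrease faster than any power of $k$. They satisfy $\lambda\|u\|\le\|\varphi\|$, $\lambda\|w\|\le\|\varphi\|$, and*
$$R(\tau):=\langle\varphi,u\rangle=\langle\varphi,w\rangle=\sum_kE_k(u)=\sum_kE_k(w).$$
*Moreover, for $f=u$ and $f=w$,*
$$\sum_k(k+1)^{2\gamma}E_k(f)\le C\tau^{-1/4}R(\tau).\tag{5.4}$$

**Proof.** We treat $u$; the case of $w$ is the same. First solve the equation projected onto $\mathcal H_{\le M}$, by the Lax–Milgram theorem. Since $X$ is skew, the solution satisfies $\sum E_k=\langle\varphi,u\rangle\le\|\varphi\|^2/\lambda$.

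Fix $s>0$ and $k_*\ge m+2$, and put $\omega_k=\max(0,(k+1)^s-k_*^s)$. Then $\omega\varphi=0$. Testing the equation with $\omega u$ gives
$$\sum_k\omega_kE_k=\sum_k(\omega_{k+1}-\omega_k)\langle Zu_k,u_{k+1}\rangle .$$
By (2.3), (5.3) and (W1),
$$\|Zu_k\|\le C(\gamma\tau)^{-1/2}(k+1)^{3/4}E_k^{1/2},\qquad\|u_{k+1}\|\le\lambda^{-1/2}E_{k+1}^{1/2}.$$
The difference $\omega_{k+1}-\omega_k$ is at most $C_s(k+1)^{s-1}$, and it vanishes for $k+2\le k_*$. Hence
$$\sum_k\omega_kE_k\le C_s(\gamma\tau\lambda)^{-1/2}k_*^{-1/4}\sum_k(k+1)^sE_k .$$
Here $C_s$ is bounded for $s\le1$. Choose $k_*=C_s'(\gamma\tau\lambda)^{-2}$, with $C'_s$ so large that the coefficient is at most $1/2$. Then
$$\sum_k(k+1)^sE_k\le2k_*^s\sum_kE_k .$$

These bounds are uniform in $M$, so a weak limit as $M\to\infty$ is a solution with rapidly decreasing $E_k$ that satisfies them too. For $s=2\gamma$ we have $k_*^s\le C\tau^{-4\gamma}\le C\tau^{-1/4}$, because $\lambda^{-\gamma}=e$ and $\gamma^{-\gamma}$ is bounded. This proves (5.4).

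By (5.1), $D$ is strongly elliptic on each $\mathcal H_k$. The equations
$$(\lambda+D)u_k=Zu_{k-1}-Z^*u_{k+1}+\varphi_k$$
then show, one derivative at a time, that all $u_k$ are smooth. They also show that $\|Du_k\|$ decreases rapidly. The remaining assertions, including uniqueness, follow by pairing the equations with $u$ and $w$. ∎

Rapid decrease justifies all rearrangements of series below.

**Lemma 5.2.** *The function $R$ is continuously differentiable, with $R'(\tau)=-\langle\dot Du,w\rangle$. Furthermore,*
$$\lim_{\tau\to0}R(\tau)=\langle\varphi,(\lambda-X)^{-1}\varphi\rangle,\qquad R(\gamma^6)\le\mathcal L^6\|\varphi\|_\lambda^2 .$$

**Proof.** The two equations give
$$R(\tau')-R(\tau)=-\langle(D_{\tau'}-D_\tau)u_{\tau'},w_\tau\rangle .$$
By (5.1), $\pm(D_{\tau'}-D_\tau)\le C|\tau'-\tau|(\gamma\tau)^{-1}D_\tau$ for $\tau'$ close to $\tau$. Subtract the equations for $u_{\tau'}$ and $u_\tau$, and pair with the difference. This shows that $u_\tau$ depends continuously on $\tau$ in the norm $(\sum E_k)^{1/2}$, and the same is true of $w_\tau$. The formula for $R'$ follows by dominated convergence.

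As $\tau\to0$, the functions $u_\tau$ stay bounded in $\mathcal H$. Any weak limit $u_0$ satisfies $\langle u_0,(\lambda+X)f\rangle=\langle\varphi,f\rangle$ for all smooth $f$ of finite degree. These $f$ form a core, so $u_0=(\lambda-X)^{-1}\varphi$.

Finally,
$$R(\tau)=2\langle\varphi,u\rangle-\langle(\lambda+D)u,u\rangle\le\langle\varphi,(\lambda+D)^{-1}\varphi\rangle .$$
Since $D=\tau B$ on $\mathcal H_{\le m}$, this is at most $\tau^{-1}\|\varphi\|^2_\lambda$. ∎

## §6. The Comparison Estimate. Part C: Removing the Damping

We now show that $R$ changes little between $\tau=\gamma^6$ and $\tau=0$. The main task is to commute $D$ with $Z$.

**Sub-lemma 6.1.** *For $k\ge1$ and smooth $f\in\mathcal H_k$,*
$$c_k\Big(\|Bf\|+\frac1k\|ZZ^*f\|\Big)\le C\gamma^{-1}\|Df\|+C\gamma^{-3}c_kk^\gamma B(f)^{1/2}.$$

**Proof.** Put $z=Z^*f$. By (2.3), $\|Zz\|\le k^{1/2}B(z)^{1/2}$. Also
$$B(z)=\langle ZBz,f\rangle=\langle Zz,Bf\rangle-\langle[B,Z]z,f\rangle .$$
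Lemma 4.1 then gives $B(z)^{1/2}\le k^{1/2}\|Bf\|+C\gamma^{-2}k^{1/2+\gamma}B(f)^{1/2}$. Therefore
$$\frac1k\|ZZ^*f\|\le\|Bf\|+C\gamma^{-2}k^\gamma B(f)^{1/2}.$$
By (W2),
$$\|Df\|\ge c_{k+1}\Big(\|Bf\|-\frac{2p}k\|ZZ^*f\|\Big)\ge c_{k+1}\Big(2\gamma\|Bf\|-C\gamma^{-2}k^\gamma B(f)^{1/2}\Big).$$
The last two displays give the claim. ∎

Let $\theta_k=1$ if $k+3>K$, and $\theta_k=0$ otherwise. So $\theta_k=1$ implies $k\ge K/2$. Call a positive sequence $\omega$ *slowly varying* if it is constant for $k+1\le K$ and $|\omega_{k+1}-\omega_k|\le C\omega_k/(k+1)$. For such a sequence put
$$\Gamma_\omega(f,f')=\langle\omega Zf,Df'\rangle-\langle Df,\omega Z^*f'\rangle .$$

**Lemma 6.2.** *For $f,f'\in\{u,w\}$,*
$$|\Gamma_\omega(f,f')|\le C\sum_k\omega_k\left[\frac{(k+1)^{1/2+\gamma}}{\gamma^3}E_k(f)^{1/2}+\frac{\theta_k\,\|Df_k\|}{\gamma^{3/2}\sqrt{(k+1)c_k}}\right]E_{k+1}(f')^{1/2}.$$

**Proof.** Sorting the terms by degree, we get
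$$\Gamma_\omega(f,f')=\sum_k\omega_{k+1}\langle[D,Z]f_k,f'_{k+1}\rangle+\sum_k(\omega_{k+1}-\omega_k)\langle Df_k,Z^*f'_{k+1}\rangle .$$
By (2.3) and (5.3),
$$\|Z^*f'_{k+1}\|\le C(k+1)^{1/2}(\gamma c_k)^{-1/2}E_{k+1}(f')^{1/2}.\tag{6.1}$$
So the second sum is bounded by the terms containing $\theta_k$ in the statement.

For the first sum, the relation $Z^*Z=ZZ^*+B$ gives, on $\mathcal H_k$,
$$[D,Z]=c_{k+2}[B,Z]+Z\big(\alpha_kB+\alpha_k'ZZ^*\big),$$
where $\alpha_k=c_{k+2}-c_{k+1}-d_{k+1}$ and $\alpha'_k=d_k-d_{k+1}$. By (W1) and (W3),
$$|\alpha_k|\le\frac{C\theta_kc_k}{k+1},\qquad|\alpha_k'|\le\frac{C\theta_kc_k}{(k+1)^2}.$$

By Lemma 4.1 and (5.3), the term with $[B,Z]$ contributes the first term in the bracket. By Sub-lemma 6.1 and (5.3),
$$\|(\alpha_kB+\alpha'_kZZ^*)f_k\|\le\frac{C\theta_k}{k+1}\Big(\gamma^{-1}\|Df_k\|+\gamma^{-7/2}c_k^{1/2}k^\gamma E_k(f)^{1/2}\Big).$$
Multiply this by (6.1). The first product is the second term in the bracket. The second product is
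$$C\theta_k\gamma^{-4}(k+1)^{\gamma-1/2}E_k(f)^{1/2}E_{k+1}(f')^{1/2}.$$
It is absorbed in the first term in the bracket, because $\theta_k=1$ implies $k+1\ge\gamma^{-1}$. ∎

We apply this lemma twice. The first application controls $\|Df_k\|$.

**Lemma 6.3.** *Let $\omega_k=c_k/\max(k+1,K)$. For $f=u$ and $f=w$,*
$$Y:=\sum_k\omega_k\|Df_k\|^2\le C\tau\big(\gamma^{-3}R+\|\varphi\|^2\big).$$

**Proof.** The sequence $\omega$ is slowly varying, and $\langle Xf,\omega Df\rangle=\Gamma_\omega(f,f)$. The equation for $f$ reads $Df=\pm Xf-(\lambda f-\varphi)$, and $\|\lambda f-\varphi\|\le2\|\varphi\|$. Since $\omega_k\le\tau$,
$$Y\le|\Gamma_\omega(f,f)|+2\|\varphi\|(\tau Y)^{1/2}.$$
In Lemma 6.2 we use the inequalities
$$\omega_k(k+1)^{1/2+\gamma}\le\tau,\qquad\theta_k\Big(\frac{\omega_k}{(k+1)c_k}\Big)^{1/2}\le\frac CK=C\tau^{1/2}.$$
They give
$$|\Gamma_\omega(f,f)|\le C\gamma^{-3}\tau R+C\gamma^{-3/2}(\tau YR)^{1/2}.$$
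As $Y$ is finite, the claim follows. ∎

**Proof of Key Lemma 3.1.** Substitute
$$Xu=\lambda u+Du-\varphi,\qquad Xw=-\lambda w-Dw+\varphi$$
into (5.2), and use $\dot c\varphi=\varphi$. By Lemma 5.2,
$$-2R'=\lambda\langle u,[\dot c,A]w\rangle+\langle\varphi,A(u-w)\rangle+\Gamma_{\dot c}(w,u)-\Gamma_{\dot c}(u,w).\tag{6.2}$$
We estimate the terms in turn.

By (W3), (2.3) and (5.3), together with $\dot c_k^2\le c_k/\tau$,
$$\|[\dot c,A]w\|^2\le C\sum_k\frac{\dot c_k^2}{k+1}B(w_k)\le\frac{CR}{\gamma\tau}.$$
Since $\lambda\|u\|\le\|\varphi\|$, the first term is at most $C\|\varphi\|(R/\gamma\tau)^{1/2}$.

The second term involves only the components of $u-w$ of degree at most $m+1$, on which $D=\tau B$. By (2.3), it is at most $C\|\varphi\|(R/\tau)^{1/2}$.

For each of the last two terms apply Lemma 6.2 with the slowly varying sequence $\dot c$. By (W4) and (5.4), the first term in the bracket contributes at most
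$$C\gamma^{-3}\tau^{-1/4}\cdot\tau^{-1/4}R .$$
For the second term in the bracket, (W1) gives
$$\frac{\theta_k\dot c_k}{\sqrt{(k+1)c_k}}\le\frac C\tau\Big(\frac{c_k}{\max(k+1,K)}\Big)^{1/2}.$$
So, by Lemma 6.3, it contributes at most
$$C\gamma^{-3/2}\tau^{-1}(YR)^{1/2}\le C\tau^{-1/2}\big(\gamma^{-3}R+\|\varphi\|^2\big).$$

Inserting these bounds in (6.2), we obtain
$$|R'(\tau)|\le C\gamma^{-3}\tau^{-1/2}\big(R(\tau)+\gamma^3\|\varphi\|^2\big),\qquad0<\tau\le\gamma^6 .$$
The integral of $\gamma^{-3}\tau^{-1/2}$ over this interval equals $2$. Gronwall's inequality and Lemma 5.2 yield
$$\langle\varphi,(\lambda-X)^{-1}\varphi\rangle\le C\big(R(\gamma^6)+\|\varphi\|^2\big)\le C\big(\mathcal L^6\|\varphi\|_\lambda^2+\|\varphi\|^2\big).$$
This proves Key Lemma 3.1, and completes the proof of the Theorem. ∎

## §7. Concluding Remarks

**7.1 The exponent for a chain.**

**Proposition 7.1.** *Let $\nu=1$, $F=v_0^2$, and $G=F-\mathbb E(F|H)$. There is $c>0$ such that, for every $T\ge2$ and all sufficiently large $n$,*
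$$\|M_TG\|^2\ge c\,T^{-1/2}(\log T)^{-3}.$$

**Proof.** For an integer $l\ge1$ and $n\ge4l$, let $\xi_x=\max(0,1-|x|/l)$. Fix a smooth function $\zeta(r)$ that equals $1$ near $r=0$ and $0$ near $r=r_0$. Let $\zeta_b$ be this function on the collar of $b$, extended by zero. Put
$$I_0=\sum_x\xi_x(v_x^2-1),\qquad I=I_0-\tfrac12\sum_{b=\{x,y\}}(\xi_x-\xi_y)\,\zeta_b\,(v_x^2-v_y^2).$$
Near the wall of $b$, the function $I$ depends on $(v_x,v_y)$ only through $v_x^2+v_y^2$. So it is smooth on $T\tilde{\mathbf Q}$, and
$$XI=\sum_b(\xi_x-\xi_y)j_b .$$
Here $j_b$ is supported over $C_b$, depends only on the variables of $x$ and $y$, and is odd and cubic in $(v_x,v_y)$.

The $j_b$ are mutually orthogonal, and so are the terms of $I-I_0$. Since $j_b$ is orthogonal to $\bar u_b$, (3.1) gives $|\langle j_b,u\rangle|^2\le C\hat B_b(u)$. Hence
$$\|XI\|_\lambda^2+\|XI\|^2+\|I-I_0\|^2\le C/l .$$
With $\lambda=1/T$, the spectral theorem and Key Lemma 3.1 give
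$$\|I-M_TI\|^2\le CT\langle XI,(\lambda-X)^{-1}XI\rangle\le CT(\log T)^6/l .$$

On the other hand, $\|I_0\|^2\ge l$. Take for $l$ a large multiple of $T^{1/2}(\log T)^3$, rounded up. Then $\|M_TI_0\|\ge\sqrt l/2$. By translation invariance, $\|M_TI_0\|\le l\,\|M_T(v_0^2-1)\|$. Therefore $\|M_T(v_0^2-1)\|^2\ge1/(4l)$. Finally, $\|M_T(v_0^2-1)\|^2=\|M_TG\|^2+2/n$. ∎

**7.2 What is not proved.** We do not obtain the uniform ergodic hypothesis for hard balls. The identity (2.2) has a formal counterpart for them, in which $\kappa$ becomes a positive measure on the boundary. But Lemma 4.1 needs (2.1), which fails for such a measure. It also needs the local product structure, which fails at triple collisions.

For the present system, our estimates are in $L^2$ of the Gibbs measure. They do not classify the stationary states of finite entropy per site, which is the nonlinear form of the hypothesis studied in [F-F-L(1994)] and [O-V-Y(1993)].

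## References

[B-K(2013)] J. Bricmont, A. Kupiainen, *Diffusion in energy conserving coupled maps*, Commun. Math. Phys. 321.

[B-K-M(1996)] A. Boutet de Monvel, G. Kazantseva, M. Măntoiu, *Some anisotropic Schrödinger operators without singular spectrum*, Helv. Phys. Acta 69.

[B-L-P-S(1992)] L. Bunimovich, C. Liverani, A. Pellegrinotti, Yu. Suhov, *Ergodic systems of $n$ balls in a billiard table*, Commun. Math. Phys. 146.

[C-L-O(2023)] G. Canestrari, C. Liverani, S. Olla, *Heat equation from a deterministic dynamics*, arXiv:2310.13338.

[D-L(2011)] D. Dolgopyat, C. Liverani, *Energy transfer in a fast-slow Hamiltonian system*, Commun. Math. Phys. 308.

[F-F-L(1994)] J. Fritz, T. Funaki, J. L. Lebowitz, *Stationary states of random Hamiltonian systems*, Probab. Theory Related Fields 99.

[G-K(1980)] V. Guillemin, D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19.

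[Gr(1978)] M. Gromov, *Manifolds of negative curvature*, J. Differential Geom. 13.

[Kac(1956)] M. Kac, *Foundations of kinetic theory*, Proc. Third Berkeley Symposium, Vol. III.

[Kh(1949)] A. I. Khinchin, *Mathematical Foundations of Statistical Mechanics*, Dover.

[L-Y(1997)] C. Landim, H.-T. Yau, *Fluctuation-dissipation equation of asymmetric simple exclusion processes*, Probab. Theory Related Fields 108.

[M(1981)] E. Mourre, *Absence of singular continuous spectrum for certain self-adjoint operators*, Commun. Math. Phys. 78.

[OAI(2026)] OpenAI, *Ergodicity of triangular billiards with an irrational angle*, preprint, github.com/openai/math.

[O-V-Y(1993)] S. Olla, S. R. S. Varadhan, H.-T. Yau, *Hydrodynamical limit for a Hamiltonian system with weak noise*, Commun. Math. Phys. 155.

[P-S(1988)] L. N. Pestov, V. A. Sharafutdinov, *Integral geometry of tensor fields on a manifold of negative curvature*, Siberian Math. J. 29.

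[R-R-W(2026)] F. Rodriguez Hertz, J. Rodriguez Hertz, W. Wu, *Ergodicity of the geodesic flow on nonpositively curved surfaces*, arXiv:2610.27697.

[Sim(2002)] N. Simányi, *Proving the ergodic hypothesis for billiards with disjoint cylindric scatterers*, arXiv:math/0207223.

[Sim(2003)] N. Simányi, *Proof of the Boltzmann–Sinai ergodic hypothesis for typical hard disk systems*, Invent. Math. 154.

[Sim(2009)] N. Simányi, *Conditional proof of the Boltzmann–Sinai ergodic hypothesis*, Invent. Math. 177.

[Sim(2013)] N. Simányi, *Singularities and non-hyperbolic manifolds do not coincide*, Nonlinearity 26.

[Sin(1963)] Ya. G. Sinai, *On the foundations of the ergodic hypothesis for a dynamical system of statistical mechanics*, Soviet Math. Dokl. 4.

[Sin(1970)] Ya. G. Sinai, *Dynamical systems with elastic reflections*, Russian Math. Surveys 25.

[Sp(1991)] H. Spohn, *Large Scale Dynamics of Interacting Particles*, Springer.

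[Sz(1994)] D. Szász, *The K-property of "orthogonal" cylindric billiards*, Commun. Math. Phys. 160.
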